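\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\CA}{\mathcal A}
\newcommand{\CC}{\mathcal C}
\newcommand{\CD}{\mathcal D}
\newcommand{\CW}{\mathcal W}
\newcommand{\bb}{\mathbf b}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dlog}{dlog}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{eg}[thm]{Example}

\title{Bethe vectors and the continuous orthonormalization of the canonical basis}
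\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The eigenlines of real Gaudin algebras form a cover of the real moduli space of cactus flower curves, and the monodromy of this cover is described by crystals. We describe the eigenvectors themselves. For all classical Lie algebras, as well as $E_6$ and $E_7$, and for arbitrary highest weights, we prove that the orthonormal Bethe basis is obtained from Lusztig's canonical basis by a Wiener-Hopf factorization of its Gram matrix. The parameters of the Gaudin algebra enter this formula only through one real number for each eigenvector.

We deduce a quantitative form of the simple spectrum theorem. The Bethe basis is Lipschitz in the parameters, the spectrum stays simple on an explicit complex neighbourhood of the real locus, and the Knizhnik-Zamolodchikov connection follows all Bethe vectors with an error which is uniform up to the boundary. The dimension of the representation is exponential in the number of tensor factors, but all of our constants are polynomial in this number and in the rank.
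\end{abstract}

\maketitle

\section{Introduction}

\subsection{Bethe vectors over the real cactus flower space}
Let $\fg$ be a simple Lie algebra with Cartan subalgebra $\fh$ and positive roots $R^+$. Let $V=V_{\lambda_1}\otimes\dots\otimes V_{\lambda_n}$ be a tensor product of finite-dimensional irreducible representations. Distinct points $z_1,\dots,z_n\in\C$ and an element $\chi\in\fh$ determine the commutative \textbf{Gaudin algebra} $\CA_\chi(z)\subset(U\fg)^{\otimes n}$. For regular $\chi$, Feigin-Frenkel-Rybnikov \cite{FFR} proved that this algebra has a cyclic vector in $V$, and that its spectrum is simple when $z$ and $\chi$ are real. For $\chi=0$, Rybnikov \cite{Ry} proved the same two statements on the space of singular vectors. We call the joint eigenvectors \textbf{Bethe vectors}.

Ilin-Kamnitzer-Li-Przytycki-Rybnikov \cite{IKLPR} introduced the cactus flower space $\overline F_n$ in order to compactify this family of algebras, and identified the equivariant fundamental group of $\overline F_n(\R)$ with the virtual cactus group. The eigenlines form a cover of $\overline F_n(\R)$ \cite{IKR}, whose monodromy is the action of this group on a tensor product of crystals \cite{HKRW,KR}.

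These theorems determine the cover as a topological space. They leave open how the eigenlines sit in $V$ and how fast they move. The second question is delicate, since a family of symmetric matrices of exponential size can have simple spectrum while its eigenvectors turn exponentially fast. In this paper we answer both questions by replacing the crystal with the canonical basis.

\subsection{The formula}\label{se:formula}
From now on, $\fg$ has type $A$, $B$, $C$, $D$, $E_6$ or $E_7$. These are the types in which every irreducible representation occurs in a tensor product of minuscule ones.

Normalize the invariant form so that $d_\alpha=(\alpha,\alpha)/2$ equals $1$ for short roots. Let $\Omega\in\fg\otimes\fg$ be the Casimir tensor and let $e_\alpha,f_\alpha,h_\alpha$ be Chevalley triples. Put $A=\sum_j z_j\chi^{(j)}$ and
\[
\omega=dA+\sum_{j<k}\Omega_{jk}\dlog(z_j-z_k)+\sum_{\alpha\in R^+}\frac{d_\alpha}2\,\Delta(e_\alpha f_\alpha+f_\alpha e_\alpha)\dlog\alpha(\chi),
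\]
where $\Delta$ is the diagonal action. The \textbf{KZ-Casimir connection} $d-t\omega$ is flat for every $t\in\C$ \cite{FMTV}. We work on the chamber $\CC$ of real points $p=(z,\chi)$ with $z_1>\dots>z_n$ and $\chi$ strictly dominant. For fixed $\chi$, its quotient by translations is an open cell of $\overline F_n(\R)$.

Let $B$ be Lusztig's canonical basis of the quantum deformation of $V$ \cite[\S27.3]{Lu}. We put $q=v^{-1}$, where $v$ is Lusztig's parameter. Let $S(q)$ be the Gram matrix of $B$ for the product of the contravariant forms \cite[\S19.1]{Lu}. At $q=1$ we get a real form of $V$ with a Euclidean structure, and a basis $\bb:\R^B\to V$.

We treat the \textbf{homogeneous case} $\chi=0$ at the same time. There we fix a weight $\nu$, replace $V$ by its space of singular vectors of weight $\nu$, and keep only the middle sum in $\omega$. We replace $B$ by the non-zero orthogonal projections of its elements to the quantum singular subspace.

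Regard $F\in\R^B$ as a diagonal matrix. We will see that there is a unique holomorphic matrix function $M_F(t)$ on the half-plane $\HH=\{\re t>0\}$ which is continuous and invertible on $\overline\HH$, tends to $1$ at infinity, and satisfies
\begin{equation}\label{eq:WH}
M_F(t)^*M_F(t)=e^{tF}\,S(e^{-\pi|t|})\,e^{-tF}\qquad\text{for }t\in\ii\R .
\end{equation}
Setting $t=0$ shows that the columns of
\[
E(F):=\bb\,M_F(0)^{-1}
\]
form an orthonormal basis of $V$. We call it the \textbf{continuous orthonormalization} of $B$. When the entries of $F$ move far apart, it becomes the Gram-Schmidt orthonormalization in the order of increasing $F_b$ (Lemma \ref{le:GS}).

Our main result is proved in Sections \ref{se:min} and \ref{se:general}.

\begin{thm}\label{th:main}
There is a real analytic map $F:\CC\to\R^B$ such that, for every $p=(z,\chi)\in\CC$, the columns $v_b(p)$ of $E(F(p))$ are the Bethe vectors of $\CA_\chi(z)$. Moreover, $\omega\,v_b=dF_b\,v_b$ for all $b\in B$.
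\end{thm}

Thus the $F_b$ are primitives of the eigenvalues of the quadratic Hamiltonians, usually called Yang-Yang functions. The map $E$ does not depend on $z$ or $\chi$.

\subsection{Uniform estimates}
Embed each $V_{\lambda_j}$ in a tensor product of minuscule representations, and let $\ell\ge n$ be the total number of factors used. For fixed $\fg$, we can take $\ell$ linear in $n$ and in the $\lambda_j$. Put
\[
m=\ell^2|R^+|,\qquad K=c\,(m\log 2m)^2 .
\]
Throughout, $c$ denotes a sufficiently large absolute constant, which may change from line to line. Norms of matrices are operator norms. We write $E_p=E(F(p))$. The following results are proved in Section \ref{se:estimates}.

\begin{thm}\label{th:estimates}
Let $p\in\CC$ and let $\xi$ be a real tangent vector at $p$.
\begin{enumerate}
\item We have $\|\partial_\xi E_p\|\le K\|\omega(\xi)\|$.
\item Suppose that the complex disc $\{p+\zeta\xi:|\zeta|\le1\}$ meets none of the hyperplanes appearing in $\omega$, and that $\|\omega(\xi)\|\le1/K$ on it. Then the Gaudin algebra has simple spectrum at every point of the disc.
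\item Let $\tau\neq0$ be real and let $U$ be the parallel transport of $d-\ii\tau\omega$ in $\CC$ from $p$ to any other point $p'$. Then
\[
\big\|\,U-E_{p'}\,e^{\ii\tau(F(p')-F(p))}E_p^{-1}\big\|\le K/|\tau| .
\]
\end{enumerate}
\end{thm}

Part (3) is an adiabatic theorem for all eigenvectors at once. It involves neither a spectral gap nor the length of the path, so $p$ and $p'$ may approach any boundary strata of the cell. Part (2) has the following consequence.

\begin{cor}\label{co:tube}
The algebra $\CA_0(z)$ has simple spectrum on singular vectors for all distinct $z_1,\dots,z_n\in\C$ such that
\[
|\im(z_j-z_k)|\le\frac{|\re(z_j-z_k)|}{3mK}\qquad\text{for all }j,k .
\]
\end{cor}

In type $A$, the spectrum is the intersection of Schubert varieties for the flags osculating the rational normal curve at $z_1,\dots,z_n,\infty$ \cite{MTV,CM}. So the corollary extends the transversality statement of the Shapiro-Shapiro conjecture from real points to a complex region of inverse polynomial width.

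\begin{cor}\label{co:circuit}
Let all $\lambda_j$ be minuscule, and suppose that $\Lambda^{-1}\le(z_j-z_k)\alpha(\chi)\le\Lambda$ for all $j<k$ and $\alpha\in R^+$. There is an explicit product of unitaries, each acting on at most two tensor factors, which is within $\eps$ of a unitary taking the tensor product basis to a basis of Bethe vectors. The length of the product is polynomial in $m$, $\Lambda$ and $1/\eps$.
\end{cor}

For the Richardson-Gaudin spin model, Lutz-Piroli-Styliaris-Cirac \cite{LPSC} gave numerical evidence that all eigenvectors can be prepared by quantum circuits of polynomial size. Corollary \ref{co:circuit} proves this, by a protocol different from theirs.

\subsection{Earlier work}
Reshetikhin-Varchenko \cite{RV} obtained Bethe vectors as leading terms of solutions of the KZ equations as $t\to\infty$. For $\mathfrak{sl}_2$, Varchenko \cite{Va} related such solutions to crystals, and Frenkel-Kirillov-Varchenko \cite{FKV} realized canonical bases by cycles of integration. Toledano Laredo-Xu \cite{TX} proved that the $R$-matrix is a Stokes matrix, and Xu \cite{Xu} obtained crystals from the WKB limit of Stokes matrices in type $A$.

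Section \ref{se:min} belongs to this circle of ideas. We need the Stokes matrix with its exact normalization, and we compute it by deforming a path into two-level crossings, as in \cite{SYCPS}. Lemma \ref{le:ode} is the usual Liouville argument from the theory of isomonodromic deformations, see \cite{Du}. Our new ingredient is positivity. For imaginary $t$ the connection is unitary, so the Stokes problem can be moved to the imaginary axis, where it becomes the positive definite problem \eqref{eq:WH}. That problem is solvable for every $F$, and its solution obeys a maximum principle which does not see the dimension.

\subsection{Generalizations}
We expect Theorem \ref{th:main} to hold in types $G_2$, $F_4$ and $E_8$, but our proof does not cover them. We do not treat trigonometric Gaudin algebras, which live on the other fibres of the degeneration in \cite{IKLPR}. We also prove no lower bound on the distance between eigenvalues.

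\section{Continuous orthonormalization}

\subsection{Factorization}
In this section $B$ is any finite set.

\begin{defn}
A \textbf{Gram function} is a symmetric $B\times B$ matrix $S(q)$ over $\R(q)$ which is regular and positive definite on $[0,1]$, with $S(0)=1$.
\end{defn}

Fix a Gram function, together with a basis $\bb:\R^B\to V$ of a Euclidean space whose Gram matrix is $S(1)$. Write $S_F(t)$ for the right side of \eqref{eq:WH}.

The \textbf{Wiener algebra} $\CW$ consists of the matrix functions $X(t)=\int_\R e^{-ts}\varphi(s)\,ds$ on $\ii\R$ with $\|X\|_\CW:=\int\|\varphi\|<\infty$. Restricting $\varphi$ to $\pm s>0$ gives $\CW=\CW_+\oplus\CW_-$, and we write $\Pi$ for the projection to $\CW_+$. Elements of $\CW_+$ extend holomorphically to $\HH$ and tend to $0$ at infinity. For scalar functions, $\|X\|_\CW$ is at most a constant times the Sobolev norm $\|X\|_{L^2}+\|X'\|_{L^2}$. Since $S(e^{-\pi|t|})-1$ and its derivative decay exponentially, $F\mapsto S_F$ is a real analytic map to $1+\CW$.

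We use the theorem of Gohberg-Krein \cite{GK}: every positive definite $G\in1+\CW$ can be written as $G=M^*M$ with $M^{\pm1}\in1+\CW_+$. Since $MG^{-1}=(M^*)^{-1}\in1+\CW_-$, we have
\begin{equation}\label{eq:Toeplitz}
M-1=\Pi\big(M(1-G^{-1})\big).
\end{equation}
In particular, $\|M-1\|_\CW\le c\|G-1\|_\CW$ whenever $\|G-1\|_\CW\le1/4$. Let $M_F$ be the factor of $S_F$.

\begin{lem}\label{le:unique}
\begin{enumerate}
\item Let $M$ be holomorphic on $\HH$, with $M^{\pm1}$ bounded, $M(t)\to1$ as $t\to+\infty$, and $M^*M=S_F$ almost everywhere on $\ii\R$. Then $M=M_F$.
\item The map $F\mapsto M_F\in1+\CW_+$ is real analytic, and $M_F(t)$ is real for $t\ge0$.
\end{enumerate}
\end{lem}

\begin{proof}
The function $MM_F^{-1}$ and its inverse are bounded and have unitary boundary values, so both are contractions on $\HH$. Thus $MM_F^{-1}$ is holomorphic and unitary, hence constant. This proves (1). Applying (1) to $\overline{M_F(\bar t)}$ gives the reality.

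Equation \eqref{eq:Toeplitz} is a linear equation for $X=M_F-1\in\CW_+$ whose coefficients are analytic in $F$. Its linear part $X\mapsto\Pi(XS_F^{-1})$ has inverse $Z\mapsto\Pi(ZM_F^*)M_F$. So the solution is analytic.
\end{proof}

We put $E(F)=\bb M_F(0)^{-1}$, an isometry $\R^B\to V$. This construction respects orthogonal direct sums. It is unchanged if we replace $(S,\bb)$ by $(gS,\sqrt{g(1)}\,\bb)$ for a scalar Gram function $g$, because $M_F$ is then multiplied by the factor of $g$, whose value at $0$ is $\sqrt{g(1)}$.

\subsection{A flat connection}
Define $\Phi_F(t)=E(F)M_F(t)e^{tF}$ for $t\in\overline\HH$.

\begin{lem}\label{le:ode}
As a function of $F\in\R^B$, it satisfies $d\Phi_F=t\,(E\,dF\,E^{-1})\,\Phi_F$.
\end{lem}

\begin{proof}
Evaluate $X(t)=d\Phi_F\,\Phi_F^{-1}$ on a real tangent vector. On the imaginary axis, $\Phi_F^*\Phi_F=S(e^{-\pi|t|})$ does not depend on $F$. So $X$ is skew-Hermitian there, and it extends by reflection to an entire function. On $\overline\HH$ we have $X=tE\,dF\,E^{-1}+o(|t|)$, so $X$ is affine in $t$. Finally $X(0)=0$, since $\Phi_F(0)=\bb$.
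\end{proof}

\subsection{Degeneration to the Gram-Schmidt process}
For disjoint $I,J\subset B$, consider the Schur complement
\[
S_{J/I}=S_{JJ}-S_{JI}S_{II}^{-1}S_{IJ}.
\]
This is a Gram function on $J$. It is the Gram matrix of the vectors indexed by $J$, projected to the orthogonal complement of those indexed by $I$. We use these projected vectors as the accompanying basis.

\begin{lem}\label{le:GS}
Let $B=B_1\sqcup\dots\sqcup B_r$. Consider a sequence $F^{(k)}$ whose restriction to $B_j$ is $F_j+u_j^{(k)}+o(1)$, where the $u_j^{(k)}$ are scalars and $u^{(k)}_{j+1}-u^{(k)}_j\to+\infty$. Then $E(F^{(k)})\to\bigoplus_jE_j(F_j)$, where $E_j$ is the continuous orthonormalization for $S_j=S_{B_j/B_1\cup\dots\cup B_{j-1}}$.
\end{lem}

\begin{proof}
Write $S=L^T(\bigoplus S_j)L$ with $L(q)$ block upper unitriangular, and put
\[
L_k(t)=e^{tF^{(k)}}L(e^{-\pi|t|})e^{-tF^{(k)}}.
\]
Each entry of $L_k-1$ is a fixed element of $\CW$ multiplied by $e^{-tu}$ with $u\to+\infty$. This translates its inverse transform to the right. So $L_k^+=1+\Pi(L_k-1)$ satisfies $\|L_k-L_k^+\|_\CW\to0$. Since $L_k^+$ is unitriangular, it and its inverse are bounded in $1+\CW_+$.

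Let $M'$ be the factor of $\bigoplus(S_j)_{F_j}$ and put $Z_k=M'L_k^+$. Then $(Z_k^*)^{-1}S_{F^{(k)}}Z_k^{-1}\to1$ in the Wiener norm. By \eqref{eq:Toeplitz}, its factor $M_{F^{(k)}}Z_k^{-1}$ tends to $1$. Setting $t=0$ gives $E(F^{(k)})\to\bb L(1)^{-1}M'(0)^{-1}$, and the columns of $\bb L(1)^{-1}$ are the projected vectors.
\end{proof}

\subsection{Estimates}
\begin{defn}
Let $a\ge2$. A Gram function has \textbf{size at most $a$} if $|B|\le e^a$, if $\|S(q)^{\pm1}\|\le e^a$ on $[0,1]$, and if $\|S(q)-1\|\le1/2$ on the complex disc $|q|\le e^{-a}$.
\end{defn}

For the rest of this section, $S$ has size at most $a$. We put $K_0=c_0a^2$, where $c_0$ is a large absolute constant. By the Schwarz lemma,
\begin{equation}\label{eq:decay}
\|S_F(t)^{\pm1}-1\|\le e^{a-\pi|t|}\qquad\text{for }t\in\ii\R,\ \pi|t|\ge a .
\end{equation}

\begin{prop}\label{pr:bound}
For all $F$ and all $t\in\overline\HH$ with $|t|\ge K_0$, we have
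\[
\|M_F(t)^{\pm1}\|\le2\qquad\text{and}\qquad\|M_F(t)-1\|\le cK_0/|t| .
\]
\end{prop}

\begin{proof}
The functions $2\log\|M_F^{\pm1}\|$ are subharmonic and bounded on $\HH$. At $\ii\tau$ they are at most $h(\tau)=a\min(1,e^{a-\pi|\tau|})$, and $\int_\R h\le a^2$. Splitting at $|\tau|=|t|/2$, we see that the Poisson integral of $h$ at $t$ is at most
\[
\frac{4a^2}{\pi|t|}+ae^{a-\pi|t|/2}\le1 .
\]
This proves the first bound.

For the second, take a smooth cutoff $0\le\phi\le1$ on $\ii\R$ with $|\phi'|\le2$, equal to $0$ for $|t|\le K_0-1$ and to $1$ for $|t|\ge K_0$. Put $G=1+\phi\,(S_F-1)$. The Wiener norm of a single entry of $G-1$ or $t(G-1)$ does not depend on $F$. We bound it by the Sobolev norm at $F=0$, using \eqref{eq:decay} and the Cauchy estimate for $S'$. Summing over the entries gives
\[
\|G-1\|_\CW+\|t(G-1)\|_\CW\le cK_0e^{3a-\pi K_0}\le e^{-K_0}.
\]

Let $M'$ be the factor of $G$, so $\|M'-1\|_\CW\le ce^{-K_0}$. By \eqref{eq:Toeplitz}, $M'-1=\int_0^\infty e^{-ts}\varphi(s)\,ds$, where $\varphi$ is the inverse transform of $X=M'G^{-1}(G-1)$. We have $\int\|\varphi'\|=\|tX\|_\CW\le ce^{-K_0}$. Integration by parts gives $\|M'(t)-1\|\le1/|t|$.

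The function $M''=M_F(M')^{-1}$ is unitary on the part of the axis where $|t|\ge K_0$. By reflection, it extends holomorphically to all $|t|>K_0$. It is bounded there by $4$ and tends to $1$ at infinity. The Schwarz lemma gives $\|M''(t)-1\|\le5K_0/|t|$, and the second bound follows.
\end{proof}

\begin{prop}\label{pr:disc}
There is an absolute constant $c_1$ with the following property. Let $H(\zeta)$ be a holomorphic operator function on the disc $|\zeta|\le\rho$, where $\rho\le1/(10c_1K_0)$, with $\|H\|\le1$. Suppose that for real $\zeta$ we have $H=E(F)F'E(F)^{-1}$, for a smooth path $F(\zeta)$ in $\R^B$. Then $E(F(\zeta))$ extends holomorphically to the disc, and
\[
\|E(F(\zeta))-E(F(0))\|\le4c_1K_0|\zeta|<1/2 .
\]
\end{prop}

\begin{proof}
For real $\zeta$, put $Y(\zeta,t)=EM_F(t)$ if $\re t>0$, and $Y(\zeta,t)=E\,(M_F(-\bar t)^*)^{-1}$ if $\re t<0$. Let $U(\zeta,t)$ solve $\partial_\zeta U=tHU$ with $U(0,t)=1$. Lemma \ref{le:ode} and its adjoint give, in both half-planes,
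\begin{equation}\label{eq:Y}
Y(\zeta,t)=U(\zeta,t)\,Y(0,t)\,e^{-t(F(\zeta)-F(0))}.
\end{equation}
The function $Y$ tends to $E$ as $t\to\infty$, and its jump across the imaginary axis is $EM_F(1-S_F^{-1})$.

Apply Cauchy's theorem to $Y\,dt/(2\pi\ii t)$ on the two halves of the region $|t|\ge K_0$. This writes $E(F(\zeta))$ as an integral of $Y$ over the circle $|t|=K_0$, plus integrals of the jump over two imaginary half-lines. By \eqref{eq:Y}, we obtain $E(F(\zeta))=Z(\zeta,F(\zeta)-F(0))$, where
\[
Z(\zeta,\delta)=\int U(\zeta,t)\,d\mu(t)\,e^{-t\delta}
\]
for a matrix-valued measure $\mu$ which does not depend on $\zeta$. By Proposition \ref{pr:bound} and \eqref{eq:decay}, $\mu$ has total variation at most $2$ on the circle and density at most $e^{a-\pi|t|}$ on the half-lines.

Now let $\zeta$ be complex and let $\delta$ be a complex diagonal matrix, with $r=|\zeta|+\|\delta\|\le1/K_0$. Since $\|U-1\|\le e^{|\zeta t|}-1$, the function $Z$ is holomorphic in this region, and
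\[
\|Z(\zeta,\delta)-Z(0,0)\|\le\int(e^{r|t|}-1)\,\|d\mu\|\le c_1K_0r
\]
for an absolute constant $c_1\ge1$. Consider the holomorphic differential equation
\[
\delta'=\diag\big(Z(\zeta,\delta)^{-1}H(\zeta)Z(\zeta,\delta)\big),\qquad\delta(0)=0 .
\]
As long as $c_1K_0r\le1/2$, its right side has norm at most $3$. So the solution exists on the whole disc and satisfies $\|\delta\|\le3|\zeta|$. For real $\zeta$, the function $F(\zeta)-F(0)$ solves the same equation. Thus $Z(\zeta,\delta(\zeta))$ is the desired extension.
\end{proof}

\section{Minuscule representations}\label{se:min}

In this section all $\lambda_j$ are minuscule, $\ell=n$, and $\chi$ is regular. The canonical basis of each factor consists of its extremal weight vectors. Their tensor products form the \textbf{standard basis} of $V$, which is orthonormal for all $q$. If $n=1$, then $S=1$ and $\omega$ is diagonal, so there is nothing to prove. We assume that $n\ge2$.

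\subsection{Normalized flat sections}
An \textbf{edge} is a triple $e=(j,k,\alpha)$ with $j<k$ and $\alpha\in R^+$. There are at most $m$ edges. Put
\[
x_e=(z_j-z_k)\alpha(\chi),\qquad N_e=f_\alpha^{(j)}e_\alpha^{(k)},\qquad\kappa_\alpha=\frac{d_\alpha}2\sum_j(h_\alpha^{(j)})^2 ,
\]
and let $\Omega^0\in\fh\otimes\fh$ be the Cartan part of $\Omega$. On a minuscule representation $e_\alpha f_\alpha+f_\alpha e_\alpha=h_\alpha^2$. Hence
\begin{gather*}
\omega=dF^0+\sum_ed_\alpha(N_e+N_e^*)\dlog x_e,\\
F^0=A+\sum_{j<k}\Omega^0_{jk}\log|z_j-z_k|+\sum_{\alpha\in R^+}\kappa_\alpha\log|\alpha(\chi)| .
\end{gather*}
The matrix $F^0$ is diagonal. We have $\|N_e\|\le1$ and $[A,N_e]=-x_eN_e$. All weights of a minuscule representation have the same length, so $\sum_{j<k}\Omega^0_{jk}$ is a scalar on each weight space of $V$.

A \textbf{real chamber} is a component of the set of real $(z,\chi)$ where no $x_e$ vanishes. Write $x(p)=\min_e|x_e|$.

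\begin{lem}\label{le:wave}
Let $t=\ii\tau\ne0$. On each real chamber $\CD$ there is a unique unitary matrix $W_\CD$ of flat sections of $d-t\omega$ such that
\[
\|W_\CD(p)-e^{tF^0(p)}\|\le c\,m^2(1+|\tau|)/x(p).
\]
For fixed $p$, we have $W_\CD(p)\to1$ as $\tau\to0$.
\end{lem}

\begin{proof}
For a flat $\Psi$, the matrix $G=e^{-tF^0}\Psi$ satisfies $dG=\eta G$, where
\begin{equation}\label{eq:eta}
\eta=t\sum_ed_\alpha\,e^{-tF^0}(N_e+N_e^*)\,e^{tF^0}\dlog x_e .
\end{equation}
Along the ray $(sz,\chi)$, $s\ge1$, each term of $\eta$ is a constant matrix of norm at most $2$ times $te^{\pm tsx_e}ds/s$. So $Q(s)=\int_s^\infty\eta$ has norm at most $cm/(sx(p))$. From the identity
\[
d\big((1+Q)G\big)=Q\eta G,
\]
we see that a unitary $G$ has a limit at $s=\infty$, which is within $cm^2(1+|\tau|)/x(p)$ of $G(p)$.

This limit does not depend on the ray. To see this, take a path in $\CD$ and multiply its $z$-coordinates by $s$. Along the new path $\int\|\eta\|$ stays bounded, while all partial integrals of $\eta$ are $O(1/s)$, by integration by parts. The same identity shows that the transport of $G$ along this path tends to $1$. We define $W_\CD$ by requiring that the common limit is $1$.

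For the last claim take $s=1/|\tau|$. Then $G(sz,\chi)=1+O(|\tau|)$, and the integral of $\|\eta\|$ over $[1,s]$ is $O(|\tau|\log s)$.
\end{proof}

\subsection{Crossing the walls}
Let $\tau>0$ and $q=e^{\pi\ii t}=e^{-\pi\tau}$. Let $\gamma$ be a complex path between real chambers $\CD$ and $\CD'$ on which no $x_e$ vanishes. Analytic continuation of $F^0$ along $\gamma$ gives $F^0-\pi\ii D_\gamma$, for a real diagonal matrix $D_\gamma$. Continue $W_\CD$ along $\gamma$ and define $\Theta_\gamma$ by
\[
W_{\CD'}\,q^{-D_\gamma}=W_\CD\,\Theta_\gamma .
\]
For $\gamma$ followed by $\gamma'$, we get
\begin{equation}\label{eq:compose}
\Theta_{\gamma\gamma'}=\Theta_\gamma\cdot\Ad(q^{D_\gamma})\Theta_{\gamma'} .
\end{equation}
By Lemma \ref{le:wave}, if $x(p)\ge R$ at both endpoints, then the transport of $d-\eta$ along $\gamma$ is
\begin{equation}\label{eq:transport}
\Theta_\gamma^{-1}+O(1/R).
\end{equation}
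Here $\eta$ is continued analytically, and the error is uniform as the endpoints move in their chambers.

A \textbf{simple crossing} is a path between adjacent real chambers along which the equation $z_j-z_k$ (with $j<k$) or $\alpha(\chi)$ (with $\alpha\in R^+$) of their common wall turns clockwise from positive to negative.

\begin{lem}\label{le:cross}
\begin{enumerate}
\item For a simple crossing of $z_j=z_k$ with $\chi$ dominant, $\Theta_\gamma$ is the corresponding operator for $n=2$, acting on the factors $j$ and $k$.
\item For $n=2$ and a simple crossing of $\alpha(\chi)=0$ with $z_1>z_2$, we have $\Theta_\gamma=1+(q^{d_\alpha}-q^{-d_\alpha})f_\alpha\otimes e_\alpha$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a generic real point $(z^0,\chi^0)$ of the wall, and multiply $z^0$ by a large number $s$. In case (1), cross the wall by moving $z_j$ so that $z_j-z_k=Re^{-\ii\theta}$, $0\le\theta\le\pi$. In case (2), move $\chi$ in the direction $h_\alpha$ so that $(z_1-z_2)\alpha(\chi)=Re^{-\ii\theta}$. Keep $R$ fixed and let $s\to\infty$.

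If $x_e$ does not vanish on the wall, then $\dlog x_e\to0$ along the path, while $\im F^0$ stays bounded. So these edges drop out of \eqref{eq:eta}. We now examine the conjugation by $e^{tF^0}$ on the other edges.

In case (1), for $l\ne j,k$ the coefficients of $\Omega^0_{jl}$ and $\Omega^0_{kl}$ in $F^0$ differ by $o(1)$, and $\Omega^0_{jl}+\Omega^0_{kl}$ commutes with the remaining $N_e$. So $\eta$ tends to the form for $n=2$. We let $R\to\infty$ and use \eqref{eq:transport} to obtain (1).

In case (2), only $N=f_\alpha\otimes e_\alpha$ remains. Where it is non-zero, it applies the reflection $s_\alpha$ to the weight of each factor. Since $s_\alpha$ fixes $\chi^0$, the operator $N$ commutes with $\sum_{\beta\ne\alpha}\kappa_\beta\log|\beta(\chi^0)|$. It also commutes with $\kappa_\alpha$ and $\Omega^0_{12}$. As before, we conclude that $\Theta_\gamma$ can be computed from
\[
\eta=y\,(e^wN+e^{-w}N^*)\,dw/w,\qquad w=tx_e,\quad y=td_\alpha .
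\]
Apart from a trivial summand, this is a sum of copies of the Bessel system
\[
\frac{d\Psi}{dw}=\begin{pmatrix}1/2&y/w\\ y/w&-1/2\end{pmatrix}\Psi .
\]
Its solutions normalized at $w=\pm\ii\infty$ are related in the right half-plane by $\Psi^-=\Psi^+(1+\sigma N)$, where $\sigma$ is entire in $y$. By symmetry the other Stokes multiplier is also $\sigma$, so the trace of the monodromy gives $2+\sigma^2=2\cos2\pi y$. To first order in $y$, we have $\sigma=y\int_{-\ii\infty}^{\ii\infty}e^w\,dw/w=2\pi\ii y$, where the contour passes to the right of $0$. Thus $\sigma=2\ii\sin\pi y=q^{d_\alpha}-q^{-d_\alpha}$.
\end{proof}

\subsection{The canonical basis}
In the standard basis, Lusztig's bar involution is $u(q)\mapsto\Theta(q)u(q^{-1})$, where $\Theta$ is the iterated quasi-$R$-matrix. The canonical basis consists of the columns of the unique matrix $C(q)$ with
\begin{equation}\label{eq:bar}
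C(q)=\Theta(q)\,C(q^{-1}),\qquad C\in1+q\operatorname{Mat}(\mathbb Z[q]),
\end{equation}
see \cite[\S27.3]{Lu}. Thus $S=C^TC$ and $\bb=C(1)$.

\begin{prop}\label{pr:Stokes}
Let $\gamma$ be the path $(e^{-\ii\theta}z,\chi)$, $0\le\theta\le\pi$, starting in $\CC$. Then $\Theta_\gamma=\Theta(q)$.
\end{prop}

\begin{proof}
First let $n=2$. The path $\gamma$ is homotopic to $(z,e^{-\ii\theta}\chi)$ followed by $(e^{-\ii\theta}z,-e^{\ii\theta}\chi)$. On the second path all $x_e$ are constant, so it contributes $1$ by \eqref{eq:transport}. The first is homotopic to the sequence of simple crossings along a minimal gallery, since both can be pushed into the convex set where $-\im\chi$ is strictly dominant. Let $\beta_1,\dots,\beta_r$ be the positive roots in the order in which they are crossed. By \eqref{eq:compose} and Lemma \ref{le:cross},
\begin{equation}\label{eq:product}
\Theta_\gamma=\prod_{l=1}^{r}\Big(1+(q^{d_{\beta_l}}-q^{-d_{\beta_l}})\Ad\big(q^{\kappa_{\beta_1}+\dots+\kappa_{\beta_{l-1}}}\big)(f_{\beta_l}\otimes e_{\beta_l})\Big),
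\end{equation}
with $l$ increasing from left to right.

We compare this with the factorization of the quasi-$R$-matrix in \cite[8.30]{Ja}, for the reduced word whose sequence of roots is $\beta_r,\dots,\beta_1$. On minuscule representations, that factorization is the product of the operators $1-(v^{d_{\beta_l}}-v^{-d_{\beta_l}})\mathsf F_{\beta_l}\otimes\mathsf E_{\beta_l}$ in the same order as in \eqref{eq:product}, where $\mathsf E_\beta,\mathsf F_\beta$ are the quantum root vectors. The braid operator for a simple root $\alpha$ acts on a minuscule representation as a signed permutation lifting $s_\alpha$, times $v^{\kappa_\alpha+d_\alpha h_\alpha/2}$. The terms linear in $\fh$ commute with $f_\beta\otimes e_\beta$. Therefore
\[
\mathsf F_{\beta_l}\otimes\mathsf E_{\beta_l}=\Ad\big(v^{\kappa_{\beta_{l+1}}+\dots+\kappa_{\beta_r}}\big)(f_{\beta_l}\otimes e_{\beta_l}).
\]
The sum of all the $\kappa_\beta$ is a scalar, and $\kappa_{\beta_l}$ commutes with $f_{\beta_l}\otimes e_{\beta_l}$. As $v=q^{-1}$, the two products agree.

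For general $n$, move $z_n$ past $z_{n-1},\dots,z_1$, and then reverse the other points. The first stage gives
\[
\Theta_{n-1,n}\cdot\Ad(q^{\Omega^0_{n-1,n}})\Theta_{n-2,n}\cdot\Ad(q^{\Omega^0_{n-1,n}+\Omega^0_{n-2,n}})\Theta_{n-3,n}\cdots .
\]
By the coproduct formula \cite[4.2.2]{Lu}, this is the quasi-$R$-matrix of the pair $(V_{\lambda_1}\otimes\dots\otimes V_{\lambda_{n-1}},V_{\lambda_n})$. The second stage gives the operator for the first $n-1$ factors, which commutes with $\sum_{j<n}\Omega^0_{jn}$. This is the recursion which defines $\Theta$.
\end{proof}

In particular, $\Theta$ is a product of one factor for each edge $e$, of the form
\begin{equation}\label{eq:factor}
1+(q^{d_\alpha}-q^{-d_\alpha})\Ad(q^{D})N_e ,
\end{equation}
where $D$ is a sum of distinct operators $\Omega^0_{jk}$ and $\kappa_\beta$. By \eqref{eq:bar}, $C-1$ is the part of $(\Theta(q)-1)C(q^{-1})$ of positive degree in $q$. Iterating this, we see that $C-1$ strictly lowers the eigenvalue of $A$ at every point of $\CC$. So $C$ is unipotent and $S$ is a Gram function.

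\begin{lem}\label{le:size}
There is $a\le cm\log2m$ such that $S$ has size at most $a$, and $\|S(q)-1\|\le1/4$ for $|q|\le e^{-a}$. Moreover, $\|C(q)^{-1}-1\|\le e^a|q|$ for $|q|\le1$.
\end{lem}

\begin{proof}
Let $L=\sum_j(n-j)(\rho^\vee)^{(j)}$, where $\rho^\vee$ is half the sum of the positive coroots. Each $N_e$ lowers $L$ by a positive integer, and the eigenvalues of $L$ lie in an interval of length $m$. The exponents of $q$ in \eqref{eq:factor} have absolute value at most $2+4n+2|R^+|\le8m$. By induction on $k$, the part of $C$ which lowers $L$ by $k$ has degree at most $8mk$. So $C$ has degree at most $8m^2$.

Put $r=1/(96m^3)$ and $X=r^{-L}Cr^L-1$, and use the supremum norm on $|q|=1$. We have
\[
\|r^{-L}\Theta r^L-1\|\le(1+2r)^m-1\le4mr .
\]
Each coefficient of a Laurent polynomial is bounded by its supremum norm. So the recursion for $C$ gives $\|X\|\le8m^2\cdot4mr\,(1+\|X\|)$, that is, $\|X\|\le1/2$. By the maximum principle, $\|C(q)^{\pm1}\|\le2r^{-m}$ for $|q|\le1$. Also $|B|\le2^m$, since the Weyl group has at most $2^{|R^+|}$ elements. The Schwarz lemma now gives all the claims with $e^a=20r^{-2m}$.
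\end{proof}

\subsection{Proof of Theorem \ref{th:main} in the minuscule case}
We first prove the formula near the maximal flower point, where all the $z_j$ are far apart.

Choose $p=(z,\chi)\in\CC$ at which $A$ has simple spectrum, and restrict to one weight space. Along the ray $(sz,\chi)$, flat sections satisfy
\begin{equation}\label{eq:ray}
\Psi'=t\,(A+\Omega_\bullet/s)\,\Psi,\qquad\Omega_\bullet=\sum_{j<k}\Omega_{jk}.
\end{equation}
The diagonal part of $\Omega_\bullet$ is a scalar $u$. For large $|s|$ there are holomorphic matrices $P(s)=1+O(1/s)$ and $F(s)=F^0(sz,\chi)+O(1/s)$, real for $s>0$, such that $F$ is diagonal and
\[
P^TP=1,\qquad P^{-1}(A+\Omega_\bullet/s)P=F' .
\]
Note that $P^{-1}P'$ is $O(s^{-2})$ and has zero diagonal.

In the variable $w=ts$, equation \eqref{eq:ray} reads $d\Psi/dw=(A+t\Omega_\bullet/w)\Psi$. By the classical theory \cite{BJL,Bo}, this equation has unique solutions of the form $(1+o(1))e^{wA}w^{tu}$ as $w\to\infty$ in the upper and in the lower half-plane, and they are entire in $t$. Continue them through the right half-plane of $w$, and multiply them on the right by $t^{-tu}e^{t(F^0(p)-A)}$. We obtain solutions $\Psi^\pm$ of \eqref{eq:ray} for $t\in\overline\HH\setminus\{0\}$, with $\Psi^\pm e^{-tF^0}\to1$ as $ts\to\pm\ii\infty$.

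For $t\in\pm\ii\R_{>0}$ we have $\Psi^\pm=W_\CC$. Proposition \ref{pr:Stokes} says that $\Psi^-=\Psi^+\Theta(e^{\pi\ii t})$ for $t\in\ii\R_{>0}$. Since $(\Psi^+)^{-1}\Psi^-$ is entire in $t$, this holds for all $t$. By \eqref{eq:bar}, we may define
\[
\Phi=\Psi^+C(e^{\pi\ii t})=\Psi^-C(e^{-\pi\ii t}).
\]
On both halves of the imaginary axis we then have
\begin{equation}\label{eq:axis}
\Phi=W_\CC\,C(e^{-\pi|t|}),\qquad\Phi^*\Phi=S(e^{-\pi|t|}).
\end{equation}

\begin{lem}\label{le:WKB}
At a sufficiently large real $s=s_0$, the function $M(t)=P^{-1}\Phi e^{-tF}$ and its inverse are bounded on $\HH$, and $M(t)\to1$ as $t\to+\infty$.
\end{lem}

\begin{proof}
Let $0\le\arg t\le\pi/2$. The other quadrant is treated in the same way, using $\Psi^-$. Consider the sector
\[
\Sigma=\{s:\ \pi/4\le\arg\big(t(s-s_0)\big)\le3\pi/4\},
\]
on which $|s|\ge s_0/\sqrt2$. The matrix $PYe^{tF}$ solves \eqref{eq:ray} provided that
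\[
Y_{b'b}(s)=\delta_{b'b}+\int_s^\infty e^{t(\varphi(s)-\varphi(s'))}\,(P^{-1}P'Y)_{b'b}(s')\,ds',\qquad\varphi=F_{b'}-F_b .
\]
We integrate along the half-line with $\arg(t\,ds')=\pi/4$ if $A_{b'}\ge A_b$, and with $\arg(t\,ds')=3\pi/4$ otherwise. These half-lines stay in $\Sigma$.

We have $\varphi'=A_{b'}-A_b+O(s^{-2})$. So for $b'\neq b$ and $s_0$ large, the exponential has modulus at most $e^{-\eps|t||s'-s|}$, where $\eps>0$ does not depend on $t$. Thus the integral operator has norm $O(1/s_0)$ on bounded holomorphic functions on $\Sigma$, uniformly in $t$. We get a solution $Y=1+O(1/s_0)$ which tends to $1$ as $s\to\infty$. The equation shows that the off-diagonal entries of $Y$ are $O(1/|t|)$. As $P^{-1}P'$ has zero diagonal, it then shows that $Y=1+O(1/|t|)$.

On the bisector of $\Sigma$, the matrix $e^{tF^0}$ is a scalar times a bounded matrix with bounded inverse. So a solution is determined by its asymptotics there, and $\Psi^+=PYe^{tF}$. Hence
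\[
M=Y\cdot e^{tF}C(e^{\pi\ii t})e^{-tF}.
\]
Here $|e^{\pi\ii t}|\le1$, and $C-1$ strictly lowers the eigenvalue of $F(s_0)$ when $s_0$ is large. So the second factor is unipotent and bounded, and it tends to $1$ as $t\to+\infty$.
\end{proof}

By \eqref{eq:axis} and Lemma \ref{le:unique}, we have $M=M_F$. Let $t\to0$ along the imaginary axis. By Lemma \ref{le:wave}, $\Phi\to C(1)=\bb$. Therefore
\[
P=\bb\,M_F(0)^{-1}=E(F),\qquad\Phi=\Phi_F .
\]
The columns of $P$ are Bethe vectors. Indeed, $A+\Omega_\bullet/s_0$ has simple spectrum, and it is a linear combination of the quadratic Gaudin Hamiltonians at $(s_0z,\chi)$.

The same $s_0$ works for all points near $p$. So we have defined a real analytic function $F$ on an open subset of $\CC$. For imaginary $t$, the matrix $\Phi_F$ is flat there by \eqref{eq:axis}. Comparing with Lemma \ref{le:ode} gives $\omega=E\,dF\,E^{-1}$.

Finally, the Gaudin algebra has simple spectrum on the convex set $\CC$. So the unit Bethe vectors $v_b$ extend real analytically to $\CC$. The forms $(v_b,\omega v_b)$ are closed on an open subset, hence everywhere, and so $F$ extends too. Since $E$ is real analytic on all of $\R^B$, both assertions of the theorem hold on $\CC$ by analytic continuation. So does the identity \eqref{eq:axis}, with $\Phi=\Phi_{F(p)}$. \qed

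\begin{eg}
Take $\fg=\mathfrak{sl}_2$ and the zero weight space of $\C^2\otimes\C^2$. There is one edge, with coordinate $x$, and
\[
C=\begin{pmatrix}1&0\\ q&1\end{pmatrix},\qquad F_1-F_2=\sqrt{x^2+4}-2\operatorname{arsinh}(2/x).
\]
The matrix $E(F)$ is the rotation by $\frac12\arctan(2/x)$. As $x$ goes from $\infty$ to $0$, the difference $F_1-F_2$ goes from $+\infty$ to $-\infty$. The two limits of $E$ are the two Gram-Schmidt orthonormalizations of the canonical basis: the standard basis, and the basis adapted to $S^2\C^2\oplus\Lambda^2\C^2$.
\end{eg}

\section{Arbitrary highest weights}\label{se:general}

We obtain the remaining cases by passing to boundary strata. Consider the following two degenerations $p_\eps$, as $\eps\to0^+$.
\begin{enumerate}
\item[(a)] Let $\lambda_{k+1}$ be minuscule and set $z_{k+1}=z_k-\eps$. The product $V_{\lambda_k}\otimes V_{\lambda_{k+1}}$ is multiplicity free. Choose a summand $V_\nu$, and let $V'$ be the tensor product with these two factors replaced by $V_\nu$.
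\item[(b)] Set $\chi=\eps\chi^0$, with $\chi^0$ fixed, and restrict to the weight space $\nu$. Let $V'$ be its subspace of singular vectors.
\end{enumerate}

\begin{prop}\label{pr:fusion}
Suppose that $S$ is a Gram function and that Theorem \ref{th:main} holds for $V$. Then the same is true for $V'$, in the homogeneous sense in case (b). Up to a scalar Gram function, the Gram function of $V'$ is a Schur complement $S_{J/I}$.
\end{prop}

\begin{proof}
The pullback of $\omega$ is $X\dlog\eps$ plus a form which is regular at $\eps=0$. The restriction of the latter form to $\eps=0$ acts on $V'$ as the form $\omega'$ for $V'$. Up to adding a scalar, $X$ is half of the Casimir operator, acting on the factors $k,k+1$ in case (a) and on all factors in case (b). Let $V_{\ge\gamma}$ be the sum of the eigenspaces of $X$ with eigenvalue at least $\gamma$.

We recall some properties of based modules from \cite[\S\S27.1, 27.3]{Lu}. The sum of the isotypic components with highest weights $\ge\mu$ is spanned by a subset of the basis. If $\mu$ is maximal, then the component of $\mu$ is a sum of copies of $V_\mu$ with their canonical bases. Tensor products of based modules are associative, and they are compatible with based submodules and quotients.

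The Casimir eigenvalue increases strictly in the dominance order. So $V_{\ge\gamma}$ and its quantum counterpart are spanned by a subset $B_{\ge\gamma}\subset B$. Put $B_\gamma=B_{\ge\gamma}\setminus B_{>\gamma}$ and $S_\gamma=S_{B_\gamma/B_{>\gamma}}$.

In case (b), the Gram function of $V'$ is by definition $S_\gamma$ for the least $\gamma$. In case (a), the projections of $B_\gamma$ are the images of the canonical bases of the modules $V'$ on which $X=\gamma$. These modules are mutually orthogonal, and the contravariant form on $V_\nu$ is unique up to a scalar. So $S_\gamma$ is the direct sum of their Gram matrices, each multiplied by a scalar $g_\nu(q)$. This scalar is the diagonal entry of $S_\gamma$ at the product of the highest weight vectors, so it is a Gram function. This proves the claims about Gram functions.

Now $\eps\,\partial_\eps F_b(p_\eps)$ is an eigenvalue of $X+O(\eps)$. By continuity, it equals $\gamma_b+O(\eps)$ for an eigenvalue $\gamma_b$ of $X$ which depends only on $b$. So
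\[
\widetilde F_b=\lim_{\eps\to0}\big(F_b(p_\eps)-\gamma_b\log\eps\big)
\]
exists, locally uniformly in the remaining parameters. Apply Lemma \ref{le:GS} to the partition of $B$ by decreasing values of $\gamma_b$. It shows that each $v_b(p_\eps)$ has a limit $\tilde v_b$, and $X\tilde v_b=\gamma_b\tilde v_b$. It also shows that the $\tilde v_b$ with $\gamma_b\ge\gamma$ span the same space as the canonical basis vectors with these labels. This space is $V_{\ge\gamma}$, so our partition is $B=\bigsqcup B_\gamma$. Hence the $\tilde v_b$ which lie in $V'$ form the continuous orthonormalization of the basis of $V'$ at $\widetilde F$.

The Gaudin algebra is generated by the images of fixed elements of $U(y^{-1}\fg[y^{-1}])$ under the homomorphisms
\[
g\,y^{-r}\mapsto\delta_{r1}\,(\chi,g)+\sum_j(w-z_j)^{-r}g^{(j)},\qquad g\in\fg,
\]
for $w$ different from all $z_j$; see \cite[\S2]{Ry}. These homomorphisms converge as $\eps\to0$, and their limits define the action of the Gaudin algebra on $V'$. Thus the $\tilde v_b$ in $V'$ are Bethe vectors. Passing to the limit in $\omega v_b=dF_b\,v_b$ gives $\omega'\tilde v_b=d\widetilde F_b\,\tilde v_b$. The spectrum on $V'$ is simple, so the continuous unit vectors $\tilde v_b$ are real analytic, and hence so are the $\widetilde F_b$.
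\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Start from a product of $\ell$ minuscule representations containing $V$. Apply case (a) repeatedly, and then apply case (b) if we are in the homogeneous case.
\end{proof}

\begin{rem}
The spectral problem is thereby reduced to the differential equation $dF=\diag(E(F)^{-1}\omega E(F))$, whose right side is real analytic on all of $\CC\times\R^B$.
\end{rem}

\section{Proofs of the uniform estimates}\label{se:estimates}

\begin{proof}[Proof of Theorem \ref{th:estimates}]
An iterated Schur complement is again a Schur complement. So, after multiplying by a scalar Gram function (which does not change $E$), the Gram function of $V$ is $S_{J/I}$, where $S$ belongs to the product of $\ell$ minuscule representations.

Take $a$ from Lemma \ref{le:size}. The inequalities $e^{-a}\le S(q)\le e^a$ on $[0,1]$ pass to Schur complements. For $|q|\le e^{-a}$ we have $\|S_{J/I}-1\|\le\frac14+\frac1{12}$. Thus $S_{J/I}$ has size at most $a\le cm\log2m$. We take $K$ to be a large absolute multiple of $(m\log 2m)^2$, and hence at least a large multiple of $K_0$.

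For (1), rescale $\xi$ so that $\|\omega(\xi)\|<1$ at $p$, and apply Proposition \ref{pr:disc} on a small disc.

For (2), apply Proposition \ref{pr:disc} on $|\zeta|\le1/K$, where $H(\zeta)$ is the value of $K\omega(\xi)$ at $p+K\zeta\xi$. We get a holomorphic basis of $V$ on the disc. By the identity theorem it consists of eigenvectors of the Gaudin algebra. So the algebra is diagonalizable at every point of the disc. It also has a cyclic vector \cite{FFR,Ry}, and therefore its spectrum is simple.

For (3), Lemma \ref{le:ode} and Theorem \ref{th:main} show that $\Phi_{F(p)}(t)$ is flat for $d-t\omega$. Hence
\[
U=E_{p'}\,M_{F(p')}(\ii\tau)\,e^{\ii\tau(F(p')-F(p))}\,M_{F(p)}(\ii\tau)^{-1}E_p^{-1}.
\]
If $|\tau|\ge K_0$, the claim follows from Proposition \ref{pr:bound}. Otherwise it holds because two unitaries are at distance at most $2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:tube}]
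A dominant minuscule weight $\mu$ satisfies $(\mu,\mu)\le(\mu,\rho)\le|R^+|$, where $\rho$ is half the sum of the positive roots. So $\|\Omega\|\le3|R^+|$ on a product of two minuscule representations, and $\sum_{j<k}\|\Omega_{jk}\|\le3m/2$ on $V$.

The points $\re z_j$ are distinct, so after reordering the factors we have $p=\re z\in\CC$. Take $\xi=\im z$. On the disc $p+\zeta\xi$, each $\dlog(z_j-z_k)(\xi)$ has modulus at most $2/(3mK)$. Now apply Theorem \ref{th:estimates}(2) at $\zeta=\ii$. Different weights $\nu$ are separated by the centre of the diagonal $U\fg$, which lies in $\CA_0(z)$ \cite{Ry}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:circuit}]
Take $\tau=cK/\eps$. By \eqref{eq:axis}, Proposition \ref{pr:bound} and Lemma \ref{le:size}, the matrix $W_\CC(p)$ is within $\eps/3$ of $E_pe^{\ii\tau F(p)}$. Take $s_0=cm^2\tau\Lambda/\eps$. By Lemma \ref{le:wave}, $W_\CC(s_0z,\chi)$ is within $\eps/3$ of a diagonal unitary. So the transport of \eqref{eq:ray} from $s=s_0$ to $s=1$, with $t=\ii\tau$, is within $2\eps/3$ of $E_p$ times a diagonal unitary.

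After a translation we may assume that $z_n=0$. The generator $\tau(A+\Omega_\bullet/s)$ of this transport is then a sum of at most $n^2$ terms, each acting on one or two factors. Their norms, the norms of their derivatives, and the length $s_0$ are all polynomial in $m$, $\Lambda$ and $1/\eps$. The first order product formula approximates the transport within $\eps/3$ by polynomially many exponentials of these terms.
\end{proof}

\end{document}
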